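\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Os}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\ur}{\mathrm{ur}}

\title{The role of differential forms of higher degree in the arithmetic of zero-cycles}
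\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a smooth proper variety with a non-zero global $n$-form. After a finite extension of the ground field, we show that $\CH_0(X)/p$ is infinite over every discretely valued henselian field of mixed characteristic whose residue field has $p$-rank at least $n-1\geq 1$. For $n\geq 3$ we also show that $X$ fails weak approximation over function fields in $n-2$ variables over a number field. No assumption is made on the prime or on the reduction of $X$. The results apply to Calabi--Yau threefolds and to hypersurfaces on which the Brauer group gives no information.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth, proper, geometrically integral variety over a field of characteristic zero, and let $A_0(X)\subseteq \CH_0(X)$ be the group of classes of zero-cycles of degree zero. Over $\mathbb C$, Mumford \cite{Mumford} and Roitman \cite{Roitman} proved that a non-zero global form of degree at least $2$ forces $A_0(X)$ to be very large. Their argument says nothing about the quotients $A_0(X)/p$, which vanish over an algebraically closed field. Over a $p$-adic field, Colliot-Th\'el\`ene \cite{CT95} conjectured that the quotients $A_0(X)/m$ are finite. Saito and Sato \cite{SS} proved this for $m$ prime to $p$, when $X$ has a suitable regular model.

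Forms of degree $2$ nevertheless have an arithmetic effect. Suppose that $X$ is defined over a number field and has a non-zero $2$-form. Bright and Newton \cite[Theorem C]{BN} showed that at a prime of good ordinary reduction there is, after a finite extension, a Brauer class with non-constant evaluation. Such a class detects non-divisible zero-cycles and obstructs weak approximation. Ambrosi, Newton and Pagano \cite{ANP} extended the result to all primes of good reduction. These theorems do not apply to a quintic threefold, whose only global forms of positive degree are $3$-forms and whose Brauer group consists of constants. This leads us to formulate the following question.

\begin{question}\label{question}
Let $n\geq 3$. Does a non-zero global $n$-form on $X$ produce zero-cycles which are not divisible by $p$, and an obstruction to weak approximation? Over which fields?
\end{question}

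Our answer is expressed in terms of the $p$-rank $r$ of a residue field $\kappa$, defined by $[\kappa:\kappa^p]=p^r$. Let $K$ be a field of characteristic zero with a discrete valuation of residue characteristic $p$, for instance a $p$-adic field, or a number field with a finite place. By a \emph{henselian extension} of $K$ we mean a henselian discretely valued field containing $K$ whose valuation induces that of $K$. The ramification index is arbitrary.

\begin{thm}\label{thm:local}
Let $X$ be a smooth, proper, geometrically integral $K$-variety with $H^0(X,\Omega^n_X)\neq0$ for some $n\geq2$. There is a finite extension of valued fields $K'/K$ such that the following holds for every henselian extension $F$ of $K'$, with residue field $\kappa$ of $p$-rank $r$.
\begin{enumerate}[label=(\alph*)]
\item If $r\geq n-1$, then $A_0(X_F)/p$ is infinite.
\item If $r=n-2\geq1$, then $A_0(X_F)$ has a quotient killed by a power of $p$ which contains Kato's group $H^{n-1}_p(\kappa)$.
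\end{enumerate}
\end{thm}

In particular, let $K'$ be $p$-adic and let $F=K'\{\{t_1\}\}\cdots\{\{t_r\}\}$ be the standard local field of dimension $r+1$. Then $A_0(X_F)/p$ is non-zero for $r=n-2\geq 1$ and infinite for $r\geq n-1$. Thus every variety with a global form of degree at least $2$ violates the analogue of Colliot-Th\'el\`ene's conjecture over some higher local field.

A discrete valuation $w$ of a finitely generated field $E$ is called \emph{divisorial} if it is defined by a prime divisor on a normal scheme of finite type over $\Z$ with function field $E$. For a number field these are the finite places.

\begin{thm}\label{thm:global}
Let $X$ be a smooth, proper, geometrically integral variety over a number field $k$, with $H^0(X,\Omega^n_X)\neq0$ for some $n\geq3$. Let $v$ be any finite place of $k$. There are a finite extension $k'/k$ and a place $v'$ above $v$ with the following property. For every finitely generated extension $E/k'$ of transcendence degree $n-2$ and every divisorial valuation $w$ of $E$ above $v'$, the set $X(E)$ is not dense in $X(E_w)$.
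\end{thm}

\begin{corollary}\label{cor:unbounded}
Let $X$ and $n$ be as in Theorem~\ref{thm:global} and let $p$ be any prime. As $E$ runs over the finitely generated extensions of $k$ of transcendence degree $n-2$, the dimension of $A_0(X_E)/p$ is unbounded.
\end{corollary}

We know of no earlier general result of this kind for forms of degree at least $3$. The bound $n-2$ is the smallest that a cohomology class of degree $n$ can give, see Remark~\ref{rmk:sharp}. We do not decide whether a $3$-form can obstruct weak approximation over a number field itself.

The proofs combine several known ideas. Detecting classes at the generic point by reduction modulo $p$ goes back to Bloch and Esnault \cite{BE}. The use of the Hodge--Tate map for this purpose is an idea that we know from work of Esnault, Kisin and Petrov. Our formula for the variation of a class on a disc is a version in arbitrary degree of the one found by Bright and Newton \cite{BN} for Brauer classes, and we prove it directly on symbols. Obstructions to weak approximation coming from higher cohomology and reciprocity were introduced by Colliot-Th\'el\`ene, see \cite{HSS}.

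\subsection{Notation}
For a discretely valued field $F$ we write $\Os_F$ for its valuation ring and $\pi$ for a uniformiser. A bar denotes reduction to the residue field. If $F$ is henselian, $F^{\ur}$ is its maximal unramified extension. For a field $\kappa$ of characteristic $p$, the forms $\Omega^q_\kappa$ are absolute differentials, and $H^{q+1}_p(\kappa)$ is the cokernel of
\[
C^{-1}-1\colon \Omega^q_\kappa\longrightarrow \Omega^q_\kappa/d\Omega^{q-1}_\kappa,
\]
where $C^{-1}$ is the inverse Cartier operator. Whenever we use coefficients $\Z/p^j$, the ground field contains $\mu_{p^j}$. We then fix compatible roots of unity and omit Tate twists. The symbol $\{b_1,\dots,b_q\}$ is the cup product of the Kummer classes of the $b_i$.

\subsection{Outline}
Section~\ref{sec:BK} recalls the Bloch--Kato filtration and proves the variation formula. In Section~\ref{sec:wild} we attach a wild cohomology class to a global form. Theorem~\ref{thm:local} is proved in Section~\ref{sec:local}, and Theorem~\ref{thm:global} and Corollary~\ref{cor:unbounded} in Section~\ref{sec:global}. Section~\ref{sec:examples} contains examples.

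\section{The Bloch--Kato filtration}\label{sec:BK}

In this section $F$ is a henselian discretely valued field of characteristic zero containing $\mu_p$, with residue field $\kappa$ of characteristic $p$. We put $e'=pe/(p-1)$, where $e$ is the valuation of $p$. This is an integer divisible by $p$.

\subsection{Graded pieces}
By \cite[Theorem 5.12]{BK}, the groups $H^q(F,\mu_{p^j}^{\otimes q})$ are generated by symbols. Hence, if $\mu_{p^j}\subset F$, the coefficient sequence gives a short exact sequence
\begin{equation}\label{eq:coeff}
0\to H^n(F,\Z/p)\xrightarrow{\ \epsilon\ } H^n(F,\Z/p^j)\to H^n(F,\Z/p^{j-1})\to0 .
\end{equation}

Write $h^n(F)=H^n(F,\Z/p)$ and $U^0=h^n(F)$. For $s\geq1$, let $U^s$ be generated by the symbols $\{1+\pi^sa,b_1,\dots,b_{n-1}\}$ with $a\in\Os_F$ and $b_i\in F^\times$. Put $\gr^s=U^s/U^{s+1}$. We use the logarithmic forms
\[
\omega^q_\kappa=\Omega^q_\kappa\oplus(\dlog\pi\wedge\Omega^{q-1}_\kappa).
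\]
Here $\dlog\pi$ is a formal closed $1$-form, and $\dlog(\pi^iu)=i\dlog\pi+\dlog\bar u$ for a unit $u$. Set $d_s\eta=d\eta+s\dlog\pi\wedge\eta$. Then $d_s^2=0$ and
\begin{equation}\label{eq:ds}
d_s(\eta_1+\dlog\pi\wedge\eta_2)=d\eta_1+\dlog\pi\wedge(s\eta_1-d\eta_2).
\end{equation}

\begin{thm}[Bloch--Kato, Kato]\label{thm:BK}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item The rule $\{b_1,\dots,b_n\}\mapsto\dlog b_1\wedge\dots\wedge\dlog b_n$ defines an injection $D_0\colon\gr^0\to\omega^n_\kappa$.
\item For $s\geq1$ there is a surjective homomorphism $\rho_s\colon\omega^{n-1}_\kappa\to\gr^s$ with
\[
\rho_s(\bar a\dlog b_1\wedge\dots\wedge\dlog b_{n-1})=\{1+\pi^sa,b_1,\dots,b_{n-1}\}.
\]
\item For $0<s<e'$ the rule $\rho_s(\eta)\mapsto d_s\eta$ defines an injection $D_s\colon\gr^s\to\omega^n_\kappa$.
\item We have $U^s=0$ for $s>e'$, and $U^{e'}\simeq H^n_p(\kappa)\oplus H^{n-1}_p(\kappa)$.
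\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Sections 4 and 5]{BK} and \cite{K82}, or the survey \cite{CT99}. Part (3) is stated there as follows. If $p\mid s$, the kernel of $\rho_s$ consists of the $\eta_1+\dlog\pi\wedge\eta_2$ with $\eta_1$ and $\eta_2$ closed. If $p\nmid s$, then $\rho_s$ is bijective on $\Omega^{n-1}_\kappa$. The first case agrees with (3) by \eqref{eq:ds}. In the second case, the relation $\{1+\pi^sa,-\pi^sa\}=0$ shows that $\rho_s$ kills $d_s\Omega^{n-2}_\kappa$. Hence $\rho_s(\eta_1+\dlog\pi\wedge\eta_2)=\rho_s(\eta_1-s^{-1}d\eta_2)$, and (3) follows from \eqref{eq:ds}.
\end{proof}

Up to normalisation, $D_s$ is the refined Swan conductor of \cite{K89} at level $e'-s$. The maps $D_s$ commute with extensions of $F$ in which $\pi$ stays a uniformiser. Since forms inject under separable algebraic extensions, a class $z\in U^s$ with $s<e'$ and $D_s(z)\neq0$ remains non-zero over $F^{\ur}$.

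\subsection{Evaluation on a polydisc}
Let $\K=\K_d(F)$ be the fraction field of the henselisation of $\Os_F[x_1,\dots,x_d]_{(\pi)}$. It has uniformiser $\pi$ and residue field $\kappa(x)=\kappa(x_1,\dots,x_d)$. It is the direct limit of the rings $\Os(\U)[1/\pi]$, where $\U\to\A^d_{\Os_F}$ is affine and \'etale, and identifies the special fibre of $\U$ with a non-empty open subset of $\A^d_\kappa$.

Let $F'$ be a henselian extension of $F$ with uniformiser $\pi$. A point $P\in\Os_{F'}^d$ whose reduction lies in this open subset lifts uniquely to $\U(\Os_{F'})$. We say that a statement holds for \emph{general} $P$ if it holds whenever $\bar P$ lies in some non-empty open subset of $\A^d_\kappa$ independent of $F'$. Every element of $\K$, and every class in the cohomology of $\K$, comes from some $\U$. It therefore has a value at general $P$, and every identity over $\K$ specialises at general $P$.

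We write $\bar P^*$ for the pull-back of forms regular at $\bar P$, with $\bar P^*\dlog\pi=\dlog\pi$. We write $\iota_i$ for contraction with $\partial/\partial x_i$, with $\iota_i\dlog\pi=0$. Let $\mathbf e_i$ be the $i$-th basis vector.

\begin{prop}\label{prop:variation}
Let $z\in U^sh^n(\K)$ with $0\leq s<e'$, and put $\Theta=D_s(z)$. For general $P\in\Os_{F'}^d$ the following hold.
\begin{enumerate}[label=(\arabic*)]
\item We have $z(P)\in U^sh^n(F')$ and $D_s(z(P))=\bar P^*\Theta$.
\item For all $l\geq1$, $\lambda\in\Os_{F'}$ and $i$, the class $z(P+\pi^l\lambda\mathbf e_i)-z(P)$ lies in $U^{s+l}h^n(F')$. Its image in $\gr^{s+l}$ is $\rho_{s+l}(\bar\lambda\,\bar P^*\iota_i\Theta)$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) is clear on symbols. For (2), put $P'=P+\pi^l\lambda\mathbf e_i$. Taylor's formula gives
\[
f(P')\equiv f(P)+\pi^l\lambda\,\frac{\partial f}{\partial x_i}(P)\pmod{\pi^{l+1}}\qquad(f\in\Os_\K).
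\]
So for $b_h\in\K^\times$ we have $b_h(P')=b_h(P)(1+\pi^lu_h)$ with $\bar u_h=\bar\lambda\,\bar P^*\iota_i\dlog b_h$. We abbreviate the wedge product of all the $\dlog b_h$ by $B$, and the product with the $h$-th factor omitted by $B_h$.

Suppose that $s=0$. We may assume that $z=\{b_1,\dots,b_n\}$. Changing one entry at a time, we find that $z(P')-z(P)$ lies in $U^l$ and has class
\[
\rho_l\Big(\sum_h(-1)^{h-1}\bar u_h\,\bar P^*B_h\Big)=\rho_l(\bar\lambda\,\bar P^*\iota_iB).
\]

Suppose that $s\geq1$. Then $z$ is a sum of symbols $\{1+\pi^ja,b_1,\dots,b_{n-1}\}$ with $j\geq s$ and $a$ a unit. For such a symbol put $\theta=d\bar a+j\bar a\dlog\pi$. We claim that its variation lies in $U^{j+l}$ and has class $\rho_{j+l}(\bar\lambda\,\bar P^*\iota_i(\theta\wedge B))$. This suffices, because $\Theta$ is the sum of the forms $\theta\wedge B$ over the symbols with $j=s$, and the other symbols vary in $U^{s+l+1}$.

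Again we change one entry at a time. Changing the first entry contributes
\[
\rho_{j+l}\big(\bar\lambda\,\bar P^*((\iota_i\theta)B)\big).
\]
For non-zero $f,g$ in the maximal ideal of $\Os_{F'}$, expanding the Steinberg relation $\{1+f(1+g),-f(1+g)\}=0$ gives
\[
\{1+f,1+g\}=-\Big\{1+\frac{fg}{1+f},\,-f(1+g)\Big\}.
\]
Take $f=\pi^ja(P)$ and $g=\pi^lu_h$. We see that changing the entry $b_h$ contributes an element of $U^{j+l}$ with class
\[
\rho_{j+l}\big((-1)^h\bar u_h\,\bar P^*(\theta\wedge B_h)\big).
\]
These contributions add up to $\rho_{j+l}(\bar\lambda\,\bar P^*\iota_i(\theta\wedge B))$, since $\iota_i$ is an antiderivation.
\end{proof}

The $p$-rank enters through the following lemma.

\begin{lemma}\label{lemma:pullback}
Assume that $\kappa$ has $p$-rank at least $q\geq1$. Let $\gamma\in\Omega^q_{\kappa(x)}$, and let $V\subseteq\A^d_\kappa$ be a non-empty open subset on which $\gamma$ is regular.
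\begin{enumerate}[label=(\arabic*)]
\item If $\gamma\neq0$, then $\bar P^*\gamma\neq0$ for some $\bar P\in V(\kappa)$.
\item If $\gamma\notin\Omega^q_\kappa$, then $\bar P^*\gamma$ takes infinitely many values for $\bar P\in V(\kappa)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $p$-independent elements $t_1,\dots,t_N\in\kappa$, with $N\geq q$, such that $\gamma$ is a $\kappa(x)$-linear combination of wedge products of the $dt_j$ and $dx_i$. Substituting $dx_i=\sum_j\mu_{ij}dt_j$ in $\gamma$ defines a rational map
\[
G\colon\A^d\times\A^{dN}\dashrightarrow\textstyle\bigwedge^q\kappa^N,\qquad (x,\mu)\mapsto G(x,\mu).
\]
Graphs of linear maps are dense in the Grassmannian of $N$-planes in a space of dimension $N+d$. A non-zero $q$-form cannot vanish on all $N$-planes. Thus $G\neq0$ if $\gamma\neq0$. Applying this to $\gamma-\gamma_0$ for constant forms $\gamma_0$, we see that $G$ is non-constant if $\gamma\notin\Omega^q_\kappa$.

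For $a_i,\mu_{ij}\in\kappa^p$, the point $\bar P$ with coordinates $a_i+\sum_j\mu_{ij}t_j$ satisfies $\bar P^*\gamma=G(\bar P,\mu)$. Since $\kappa^p$ is infinite, the pairs $(\bar P,\mu)$ obtained in this way are Zariski dense. Both statements follow.
\end{proof}

\section{Wild classes from global forms}\label{sec:wild}

\begin{defi}
Let $F$ be as in Section~\ref{sec:BK}, with $\mu_{p^j}\subset F$. Let $T_j\subseteq H^n(\K,\Z/p^j)$ be the subgroup generated by the image of $H^n(F,\Z/p^j)$ and by the classes $\chi\cup\{b_1,\dots,b_{n-1}\}$, where $\chi\in H^1(\K,\Z/p^j)$ is unramified and $b_i\in\K^\times$. A class is \emph{wild} if it does not belong to $T_j$.
\end{defi}

The aim of this section is to prove the following result.

\begin{prop}\label{prop:wild}
Let $K$ be as in the introduction. Let $X$ be a smooth, proper, geometrically integral $K$-variety of dimension $d$ with $H^0(X,\Omega^n_X)\neq0$, where $n\geq1$. There are an integer $m\geq1$, a finite extension of valued fields $K'/K$ containing $\mu_{p^m}$, and a class $c\in H^n(X_{K'},\Z/p^m)$ with the following property. For every henselian extension $F$ of $K'$ there is an $F$-morphism $\Spec\K_d(F)\to X_F$ along which $c$ pulls back to a wild class.
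\end{prop}

\subsection{The Hodge--Tate map}
Let $C$ be a complete algebraically closed extension of $\Q_p$, and let $Y$ be a smooth rigid space over $C$. Let $\nu$ be the projection from the pro-\'etale site to the \'etale site. Scholze \cite[Proposition 3.23 and Lemma 3.24]{Scholze} constructs isomorphisms $R^n\nu_*\widehat{\Os}_Y(n)\simeq\Omega^n_Y$. They are multiplicative and send the Kummer class of a unit $f$ to $\dlog f$. We obtain a map
\[
\HT\colon H^n_{\text{pro\'et}}(Y,\Z_p(n))\longrightarrow H^0(Y,\Omega^n_Y),
\]
which is natural in $Y$ and in $C$. We need two properties of it.
\begin{enumerate}[label=(H\arabic*)]
\item If $Y$ is proper, the image of $\HT$ spans $H^0(Y,\Omega^n_Y)$. This follows from the degeneration of the Hodge--Tate spectral sequence \cite[Theorem 13.3]{BMS}.
\item Let $R$ be the $p$-adic completion of an \'etale $\Os_C[x_1^{\pm1},\dots,x_d^{\pm1}]$-algebra, and let $Y$ be its generic fibre. Then the image of $\HT$ lies in $p^{-1}\bigoplus_{|I|=n}R\dlog x_I$.
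\end{enumerate}
For (H2), note that $\HT$ factors through $H^n(Y,\widehat{\Os}^+_Y(n))$. This module is almost isomorphic to the group cohomology of the tower obtained by extracting $p$-power roots of the $x_i$. That cohomology is the direct sum of a torsion module and the free $R$-module on the products of the Kummer classes of the $x_i$, see \cite[Section 8.1]{BMS}.

\subsection{Proof of Proposition~\ref{prop:wild}}
Fix an extension of the valuation to an algebraic closure of $K$, and let $C$ be its completion. After a finite extension of $K$, the variety $X$ is birational to a geometrically integral hypersurface $G(x_1,\dots,x_d,y)=0$, where $G$ vanishes at the origin and $\partial G/\partial y$ equals $1$ there. Replace $G$ by $p^{-N}G(p^{2N}x,p^Ny)$ with $N$ large. Then $G$ has integral coefficients and reduces to $y$.

The locus $G=0$, $\partial G/\partial y\neq0$ is \'etale over $\A^d_{\Os_K}$, and the projection is an isomorphism on special fibres. Shrinking it around the generic point of its special fibre, we obtain an affine scheme $\U$ with the following properties: it is \'etale over $\mathbb G_{m,\Os_K}^d$, its special fibre maps isomorphically onto a non-empty open subset of $\A^d$, and its generic fibre is an open subset of $X$. For every henselian extension $F$, it provides a morphism $\Spec\K_d(F)\to X_F$.

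By (H1), there is $\tilde c\in H^n(X_C,\Z_p(n))$ with $\HT(\tilde c)\neq0$. Let $R_0$ be the $p$-adic completion of $\Os(\U_{\Os_C})$. On its generic fibre write $\HT(\tilde c)=\sum f_I\dlog x_I$. Some $f_I$ is non-zero. Write $f_I=\lambda g$, where $\lambda\in C^\times$ and $g\in R_0$ has non-zero reduction modulo the maximal ideal of $\Os_C$. Choose $m$ with $|p^{m-1}|<|\lambda|$. Choose a finite extension $K'\supset\mu_{p^m}$ such that $\tilde c$ modulo $p^m$ comes from a class $c\in H^n(X_{K'},\Z/p^m)$.

Let $F$ be a henselian extension of $K'$, and embed $C$ over $K'$ in the completed algebraic closure $C_F$ of $F$. Suppose that the pull-back of $c$ to $\K_d(F)$ lies in $T_m$. Then for some $c_0\in H^n(F,\Z/p^m)$ the class $c-c_0$ vanishes over $\K_d(F)^{\ur}$. Hence it vanishes on the generic fibre of an affine \'etale $\U_{\Os_F}$-scheme $\V$ with non-empty special fibre. As $c_0$ vanishes over $C_F$, the class $c$ vanishes on $\V_{C_F}$.

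Let $R$ be the $p$-adic completion of $\Os(\V_{\Os_{C_F}})$. The restriction of $\tilde c$ to the generic fibre of $R$ is divisible by $p^m$. By (H2) we get $\lambda g\in p^{m-1}R$. So $g$ reduces to zero on the special fibre of $\V_{\Os_{C_F}}$. This is impossible, because that fibre is non-empty and \'etale over the special fibre of $\U_{\Os_{C_F}}$, which is integral. \qed

\section{Zero-cycles over henselian fields}\label{sec:local}

We keep the notation of Section~\ref{sec:BK}. Let $n\geq2$, and let $r$ be the $p$-rank of $\kappa$. We assume that $r\geq1$, so that $\kappa$ is infinite and general points exist in $\Os_F^d$.

\subsection{Classes modulo $p$}

\begin{prop}\label{prop:modp}
Let $z\in h^n(\K)$ be wild. Let $V\subseteq\A^d_\kappa$ be a sufficiently small non-empty open subset, and consider the points $P\in\Os_F^d$ with $\bar P\in V$.
\begin{enumerate}[label=(\alph*)]
\item If $r\geq n-1$, the classes $z(P)$ have infinitely many images in $h^n(F^{\ur})$.
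\item If $r=n-2$, every element of $h^n(F)$ has the form
\[
z(P_1)-z(P_2)+z(P_3)-z(P_4)
\]
for four such points with the same reduction.
\end{enumerate}
\end{prop}
\begin{proof}
We may subtract from $z$ any class coming from $F$. Do this so that $z\in U^s$ with $s$ as large as possible. The Kummer character of $1+\pi^{e'}a$ is unramified, so $U^{e'}\subseteq T_1$. Since $z$ is wild, we get $s<e'$. Write
\[
\Theta=D_s(z)=\alpha+\dlog\pi\wedge\beta,\qquad \alpha\in\Omega^n_{\kappa(x)},\quad\beta\in\Omega^{n-1}_{\kappa(x)}.
\]
Then $\Theta\notin\omega^n_\kappa$. Indeed, otherwise Proposition~\ref{prop:variation}(1) would give $D_s(z-z(P))=0$ for general $P$, contradicting the choice of $s$. If $p\nmid s$, the equation $d_s\Theta=0$ and \eqref{eq:ds} give
\begin{equation}\label{eq:alphabeta}
\alpha=s^{-1}d\beta.
\end{equation}
If $p\mid s$, then $s+1<e'$, because $p\mid e'$.

\smallskip
(a) If $\beta\notin\Omega^{n-1}_\kappa$, then $\bar P^*\beta$ takes infinitely many values by Lemma~\ref{lemma:pullback}. We conclude by Proposition~\ref{prop:variation}(1).

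Suppose that $\beta\in\Omega^{n-1}_\kappa$. Then $\alpha\notin\Omega^n_\kappa$, and $p\mid s$ by \eqref{eq:alphabeta}. If $\iota_i\alpha=0$ for all $i$, then $\alpha$ is a non-zero element of $\Omega^n_\kappa\otimes_\kappa\kappa(x)$. So $r\geq n$, and the previous argument applies to $\alpha$.

Otherwise choose $i$ with $\iota_i\alpha\neq0$. By Lemma~\ref{lemma:pullback} there is $P$ with $\eta=\bar P^*\iota_i\alpha\neq0$. Since $\iota_i\beta=0$, Proposition~\ref{prop:variation}(2) gives
\[
D_{s+1}\big(z(P+\pi\lambda\mathbf e_i)-z(P)\big)=d(\bar\lambda\eta)+\dlog\pi\wedge\bar\lambda\eta .
\]
These forms are distinct for distinct $\bar\lambda\in\kappa$. This proves (a).

\smallskip
(b) Here $\Omega^{n-1}_\kappa=0$ and $\Omega^{n-2}_\kappa$ is a line. Thus $\omega^n_\kappa=0$, and Theorem~\ref{thm:BK} gives
\begin{equation}\label{eq:top}
h^n(F)=U^{e'}=\rho_{e'}(\dlog\pi\wedge\Omega^{n-2}_\kappa)\simeq H^{n-1}_p(\kappa).
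\end{equation}

Suppose first that $\beta\neq0$. As $\Omega^{n-1}_\kappa=0$, we have $\iota_i\beta\neq0$ for some $i$. Choose $P$ with $\eta=\bar P^*\iota_i\beta\neq0$. The form $\bar P^*\iota_i\alpha$ lies in $\Omega^{n-1}_\kappa$ and so vanishes. Proposition~\ref{prop:variation}(2) therefore gives
\[
z(P+\pi^{e'-s}\lambda\mathbf e_i)-z(P)=\rho_{e'}(-\dlog\pi\wedge\bar\lambda\eta).
\]
By \eqref{eq:top}, these differences exhaust $h^n(F)$. Note that this step used only $s<e'$ and $\beta\neq0$.

Suppose now that $\beta=0$. Then $\alpha\neq0$, so $p\mid s$ by \eqref{eq:alphabeta}, and $\iota_i\alpha\neq0$ for some $i$. Let $\K'=\K_{d+1}(F)$, with variables $x$ and $y$. The point $x\in\Os_{\K'}^d$ is general. Proposition~\ref{prop:variation}(2), applied with $F'=\K'$, shows that
\[
z'=z(x+\pi y\mathbf e_i)-z(x)
\]
lies in $U^{s+1}h^n(\K')$, and that the $\dlog\pi$-component of $D_{s+1}(z')$ is $y\,\iota_i\alpha\neq0$. The previous step applies to $z'$. So every element of $h^n(F)$ is the difference of the values of $z'$ at two general points with the same reduction. Expanding the definition of $z'$ gives the four points in the statement.
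\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
We prove a more precise result. A class in $H^n(X_F,\Z/p^j)$ defines, by evaluation and corestriction, a homomorphism from $\CH_0(X_F)$ to $H^n(F,\Z/p^j)$. It respects rational equivalence because it is the trace of the cup product with the cycle class.

\begin{thm}\label{thm:precise}
Let $X$, $m$, $K'$ and $c$ be as in Proposition~\ref{prop:wild}, with $n\geq2$. Write $c_j$ for the reduction of $c$ modulo $p^j$. Let $F$ be a henselian extension of $K'$ with residual $p$-rank $r\geq1$. There is $j$ with $1\leq j\leq m$ such that:
\begin{enumerate}[label=(\alph*)]
\item if $r\geq n-1$, then $c_j$ takes infinitely many values on $X(F)$;
\item if $r=n-2$, then the differences of values of $c_j$ on $X(F)$ generate a group containing $\epsilon(h^n(F))$.
\end{enumerate}
\end{thm}
\begin{proof}
Pull the classes $c_j$ back to $\K$, and let $j\geq1$ be the least integer for which $c_j$ is wild. The reduction map $T_j\to T_{j-1}$ is surjective. Indeed, classes over $F$ lift by \eqref{eq:coeff}, and unramified characters lift because a field of characteristic $p$ has $p$-cohomological dimension at most $1$. By \eqref{eq:coeff} for $\K$ we can therefore write
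\[
c_j=\tau+\epsilon(z),\qquad\tau\in T_j,\quad z\in h^n(\K).
\]
Since $\epsilon(T_1)\subseteq T_j$, the class $z$ is wild. A general $P\in\Os_F^d$ determines a point of $X(F)$, at which $c_j$ has the value $\tau(P)+\epsilon(z(P))$.

For general $P$, the image of $\tau(P)$ over $F^{\ur}$ does not depend on $P$. As $\epsilon$ is injective over $F^{\ur}$, part (a) follows from Proposition~\ref{prop:modp}(a).

Moreover, $\tau(P)$ depends only on $\bar P$. To see this, consider a generator $\chi\cup\{b_1,\dots,b_{n-1}\}$ and general points $P,P'$ with the same reduction. Then $\chi(P)=\chi(P')$. Each $b_i(P')/b_i(P)$ is a principal unit, hence a norm from the unramified extension defined by $\chi(P)$. Its cup product with $\chi(P)$ is thus zero. So $\tau$ cancels in the alternating sums of Proposition~\ref{prop:modp}(b), which gives part (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
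In case (a), Theorem~\ref{thm:precise} shows that $A_0(X_F)/p^j$ is infinite. Hence $A_0(X_F)/p$ is infinite. In case (b), the image of $A_0(X_F)$ in $H^n(F,\Z/p^j)$ contains $\epsilon(h^n(F))$. This subgroup is isomorphic to $H^{n-1}_p(\kappa)$ by \eqref{eq:coeff} and \eqref{eq:top}.
\end{proof}

\begin{rmk}\label{rmk:sharp}
If $r<n-2$, then $\omega^{n-1}_\kappa=0$, and so $h^n(F)=0$ by Theorem~\ref{thm:BK}. If $F$ is a local field of dimension $n-1$ with first residue field of characteristic $p$, then $h^n(F)\simeq H^{n-1}_p(\kappa)\simeq\Z/p$. Therefore neither bound in Theorem~\ref{thm:precise} can be lowered.
\end{rmk}

\section{Weak approximation over function fields}\label{sec:global}

We use the following reciprocity law of Kato \cite[Section 1]{K86}. For a scheme $\mathcal W$ of finite type over $\Z$, let $\mathcal W_a$ be the set of points whose closure has dimension $a$. For every integer $N\geq1$ there are residue maps
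\[
\partial\colon\bigoplus_{x\in\mathcal W_a}H^{a+1}(\kappa(x),\Z/N(a))\longrightarrow\bigoplus_{y\in\mathcal W_{a-1}}H^{a}(\kappa(y),\Z/N(a-1)),
\]
and $\partial\circ\partial=0$. In characteristic $p$ the coefficients are understood in the logarithmic de Rham--Witt sense. The residue at a discrete valuation factors through the completion and vanishes on classes coming from the valuation ring. For an unramified character $\chi$ and units $u_i$, it sends $\chi\cup\{u_1,\dots,u_{a-1},\pi\}$ to $\pm\bar\chi\cup\{\bar u_1,\dots,\bar u_{a-1}\}$.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Apply Proposition~\ref{prop:wild} to the valued field $(k,v)$. We obtain $(k',v')$ and a class $c$ on $X_{k'}$. Let $E$ and $w$ be as in the statement. Choose a normal model $\mathcal W$ of $E$ on which $w$ is defined by a prime divisor $W$. After shrinking $\mathcal W$, we may assume that $W$ is its whole fibre at $p$, as a set. Then $W$ has dimension $n-2\geq1$, so the residue field of $F=E_w$ has $p$-rank $n-2$. Let $j$ be given by Theorem~\ref{thm:precise}.

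Choose a regular closed point $o\in W$ with local parameters $\bar u_1,\dots,\bar u_{n-2}$. Let $y$ be the generic point of the divisor $\bar u_{n-2}=0$ through $o$. Consider the function
\[
\Phi\colon X(F)\longrightarrow H^{n-2}(\kappa(y),\Z/p^j(n-3)),\qquad\Phi(P)=\partial_y\partial_W\,c_j(P).
\]

The function $\Phi$ is locally constant. Indeed, $c_j-c_j(P)$ vanishes on an \'etale neighbourhood of $P$ having an $F$-point above $P$. By the implicit function theorem, the $F$-points of that neighbourhood cover an open neighbourhood of $P$ in $X(F)$.

The function $\Phi$ vanishes on $X(E)$. Let $P\in X(E)$, and let $D\neq W$ be a prime divisor of $\mathcal W$ containing $y$. Then $D$ has generic characteristic zero, so its local ring contains $k'$. Since $X$ is proper, $P$ extends to this local ring. Hence $\partial_D\,c_j(P)=0$. The component at $y$ of the equation $\partial\partial\,c_j(P)=0$ now reads $\Phi(P)=0$.

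Finally, $\Phi$ does not vanish on $X(F)$. Choose $a\in\Os_{W,o}$ such that $T^p-T-a(o)$ is irreducible over the finite field $\kappa(o)$. Let $\chi$ be the unramified character of $F$ defined by $T^p-T=a$. Lift the $\bar u_i$ to units of $F$, and put
\[
\xi=\chi\cup\{u_1,\dots,u_{n-2},\pi\}\in h^n(F).
\]
Taking successive residues of $\epsilon(\xi)$ along $\pi,\bar u_{n-2},\dots,\bar u_1$ gives a character of order $p$ of $\kappa(o)$. In particular, $\partial_y\partial_W\,\epsilon(\xi)\neq0$. By Theorem~\ref{thm:precise}(b), the class $\epsilon(\xi)$ is an integral combination of values of $c_j$ on $X(F)$. So $\Phi$ is non-zero on a non-empty open subset of $X(F)$, and this subset does not meet $X(E)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unbounded}]
Choose a place $v$ above $p$, and let $(k',v')$ be as above. Let $F$ be the henselisation of $k'(t_1,\dots,t_{n-2})$ at the Gauss valuation above $v'$. Its residue field is $\kappa=\F_q(t_1,\dots,t_{n-2})$.

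The group $h^n(F)\simeq H^{n-1}_p(\kappa)$ is infinite. Indeed, let $\chi$ be a character of order $p$ of $\F_q$, and let $f$ run over the monic irreducible polynomials of degree prime to $p$. The classes $\chi\cup\{f(t_1),t_2,\dots,t_{n-2}\}$ are linearly independent, as their residues along $f(t_1)=0$ show.

Given $N$, Theorem~\ref{thm:precise}(b) provides $N$ cycles of degree zero on $X_F$ whose values generate a group $(\Z/p)^N$. They are defined over a finite extension $E\subset F$ of $k'(t_1,\dots,t_{n-2})$. Thus $A_0(X_E)$ has a quotient killed by $p^j$ which contains $(\Z/p)^N$. It follows that $A_0(X_E)/p$ has dimension at least $N$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $X$ be a smooth quintic threefold over a number field, or any Calabi--Yau threefold, and let $p$ be any prime. There is a number field $k'$, with a place $v'$ above $p$ and completion $K'$, such that:
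\begin{enumerate}[label=(\alph*)]
\item $X$ fails weak approximation over the function field of every curve over $k'$, at every divisorial valuation above $v'$;
\item $A_0(X_F)/p\neq0$ for $F=K'\{\{t\}\}$;
\item $A_0(X_F)/p$ is infinite for $F=K'\{\{t_1\}\}\{\{t_2\}\}$.
\end{enumerate}
A quintic threefold is geometrically simply connected, and its Brauer group consists of constants over every extension of the ground field. So neither finite covers nor Brauer classes account for these statements.
\end{example}

\begin{example}
Let $X\subset\mathbb P^{n+1}$ be a smooth hypersurface of degree at least $n+2$ over a number field, with $n\geq3$. The conjectures of Bloch and Beilinson predict that $A_0(X_E)$ is torsion when $E$ is finitely generated of transcendence degree at most $n-2$. By Corollary~\ref{cor:unbounded}, this vanishing cannot hold integrally for any such $X$, even after inverting all primes but one.
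\end{example}

The converse of Theorem~\ref{thm:local}(a) does not hold, as the last example shows.

\begin{example}
Let $F=\Q_2\{\{t\}\}$, with residue field $\kappa=\F_2((t))$. Let $X$ be the Ch\^atelet surface
\[
y^2-2z^2=x(x-8)(16x+1).
\]
It is geometrically rational, so it has no global forms of positive degree. The quaternion algebra $(x,2)$ lies in $\Br(X)$. For $x\in\Os_F^\times$ the right-hand side equals $x^2(1-8/x)(1+16x)$, which is a square. Hence every unit is the $x$-coordinate of an $F$-point. If $(x,2)=(x',2)$ in $\Br(F)$, then $x/x'$ is a norm from $F(\sqrt2)$, so its reduction is a square. Since $\kappa^\times/\kappa^{\times2}$ is infinite, so is $A_0(X_F)/2$.
\end{example}

\end{document}
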